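# Integral homotopy types from cochains and from divided power forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a subring $\Lambda\subset\mathbb R$ such that singular cochains with coefficients in $\Lambda$ embed nilpotent spaces of finite type fully faithfully into $E_\infty$-$\Lambda$-algebras. No Frobenius, binomial or other extra structure is needed. We determine all rings with this property, and the essential image on simply connected spaces. We deduce that the Grothendieck–Cartan–Miller algebra of divided power forms, regarded only as a commutative dg ring up to quasi-isomorphism, is a complete invariant of the integral homotopy type. We also prove an integral nonabelian de Rham theorem. In particular we answer a question of Schommer-Pries and Stapleton on $0|1$-dimensional field theories.

## 1. Introduction

Let $\mathcal N$ be the $\infty$-category of connected nilpotent spaces of finite type, meaning that each integral homology group is finitely generated. For a commutative ring $S$, let $\mathrm{CAlg}_S$ be the $\infty$-category of $E_\infty$-$S$-algebras, and write $S^X=C^*(X;S)$. Let
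$$\Gamma=\bigoplus_{w\ge0}\mathbb Z\gamma_w\subset\mathbb Q[t],\qquad \gamma_w=t^w/w!,\qquad \Gamma_S=S\otimes\Gamma .$$

Schommer-Pries and Stapleton [SPS] identify Sullivan's polynomial forms on a simplicial set $X$ with $0|1$-dimensional supersymmetric field theories. Over a general ring $S$, their field theories come from the algebra $\Omega_S(X)$ of *divided power forms* [G1, Ca, Mi], a strictly commutative dg algebra over $\Gamma_S$. They recover $H^*(X;S)$ additively, together with multiples of the cup product, and ask whether the ring can be recovered.

The larger question is how much of Sullivan's theory [Su] survives over the integers. That theory has three main features.

1. Cochains with coefficients in a single ring give a fully faithful functor.
2. A strictly commutative algebra of forms determines the homotopy type.
3. Homotopy classes of maps into a space are concordance classes of solutions of a system of differential equations.

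We establish all three for integral homotopy types.

### Previous results

Cochains with coefficients in $\mathbb Q$ are fully faithful on the rationalizations of spaces in $\mathcal N$ (Sullivan [Su]). Cochains with coefficients in $\overline{\mathbb F}_p$ are fully faithful on their $p$-completions (Mandell [M1]). The $E_\infty$-algebra $\mathbb Z^Y$ determines $Y\in\mathcal N$, but the functor $Y\mapsto\mathbb Z^Y$ is not full (Mandell [M2]). Toën [To] proved the analogue for cosimplicial rings.

The known fully faithful integral models use other structures:

- $E_\infty$-rings with coherently trivialized Frobenius (Yuan [Yu], for finite simply connected complexes);
- binomial rings (Horel [Ho], Kubrak–Shuklin–Zakharov [KSZ]);
- $\lambda$-rings with trivialized Adams operations (Antieau [An]);
- coalgebras of various kinds (Blomquist–Harper [BH], Stelzer [St]).

Grothendieck hoped that divided power forms might recover simply connected homotopy types [G2, §94]. Cartan and Miller computed their cohomology, and Flynn-Connolly [FC] identified a $p$-adic variant with a décalage of the cochains. The Steenrod operations prevent a commutative dg ring from being equivalent to $\mathbb Z^Y$ in general. This has been taken as a reason not to expect such a ring to determine $Y$; see the introductions of [RS] and [FC]. Richter and Sagave [RS] obtain a complete invariant by passing to commutative monoids in a category of diagrams of complexes.

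Feature 3 is known for rational and real homotopy types [Su, FSS].

### New results

**Theorem A.** *There is a subring $\Lambda\subset\mathbb R$ such that, for every space $X$ and every $Y\in\mathcal N$, the map*
$$\mathrm{Map}(X,Y)\longrightarrow \mathrm{Map}_{\mathrm{CAlg}_\Lambda}(\Lambda^Y,\Lambda^X)$$
*is an equivalence.*

Theorem 3.4 characterizes all commutative rings with this property. Theorem 5.1 identifies the essential image on simply connected spaces. Our ring $\Lambda$ contains a copy of $\Gamma$, which is used in the next statement. Write $\Omega=\Omega_{\mathbb Z}$.

**Theorem B.** *Two spaces $X,Y\in\mathcal N$ are weakly equivalent if and only if $\Omega(X)$ and $\Omega(Y)$ are connected by a zigzag of quasi-isomorphisms of commutative dg rings. Moreover, there is a natural equivalence*
$$Y\simeq\mathrm{Map}_{\mathrm{CAlg}_\Gamma}(\Omega(Y),\Lambda).$$

Forms have a second grading, the *weight*, which is their degree of homogeneity. Let $\Omega^{\mathrm{gr}}_S(X)$ be the resulting weight-graded algebra.

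**Theorem C.** *For every commutative ring $S$ and simplicial set $X$, the $E_\infty$-algebra $S^X$ is naturally the weight-zero part of a localization of $\Omega^{\mathrm{gr}}_S(X)$. For all $X$ and $Y$,*
$$\mathrm{Map}\big(\Omega^{\mathrm{gr}}_S(Y),\Omega^{\mathrm{gr}}_S(X)\big)\simeq\mathrm{Map}_{\mathrm{CAlg}_S}(S^Y,S^X),$$
*where the left side is formed in weight-graded $E_\infty$-$\Gamma_S$-algebras. In particular $\Omega^{\mathrm{gr}}_\Lambda$ is fully faithful on $\mathcal N$.*

The last theorem involves only strict algebras and strict maps. A *Sullivan algebra* is a weight-graded commutative dg $\Gamma$-algebra obtained by freely adjoining generators in a sequence of stages, with the differential of each generator lying in an earlier stage. Even generators are polynomial and odd generators are exterior. A generator of degree $q\in\mathbb Z$ must have weight $w\ge\max(q,0)$. Two maps into $\Omega^{\mathrm{gr}}_S(X)$ are *concordant* if they are the two restrictions of a map into $\Omega^{\mathrm{gr}}_S(X\times\Delta^1)$.

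**Theorem D.** *For every $Y\in\mathcal N$ there is a countably generated Sullivan algebra $M$ with a bijection*
$$[X,Y]\cong\{\text{homomorphisms }M\to\Omega^{\mathrm{gr}}_\Lambda(X)\}/\text{concordance},$$
*natural in the simplicial set $X$. The same holds with $E^n(X)$ in place of $[X,Y]$, for every $n\in\mathbb Z$ and every spectrum $E$ with finitely generated homotopy groups.*

This includes $KO$, $KU$, $MU$, $tmf$ and stable cohomotopy. Section 9 gives the field-theoretic consequences.

### Method and scope

Mandell's proof that integral cochains are not full uses the arithmetic square, Witt vectors, and invariance under square-zero extensions [M2]. We use these ideas in Section 3. There are two new ingredients.

The first is a transfinite construction of a ring whose rational part exactly cancels the excess in its $p$-adic parts. The second is that $\Omega(Y)$ differs from $\mathbb Z^Y\otimes\Gamma$ by a module which cannot be detected by maps into $\Lambda$. The idea that a module $V$ is remembered by the high-weight part of $V\otimes\Gamma$ goes back to Grothendieck's "shadows of modules" [G1].

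The ring $\Lambda$ is not canonical, and its construction uses the axiom of choice. The full faithfulness in Theorem C concerns $E_\infty$-maps; we make no claim about fullness in the localization of strict algebras at quasi-isomorphisms. Theorem D builds its equations from the given cohomology theory, so it does not prove the Stolz–Teichner conjecture on $2|1$-dimensional theories.

## 2. Conventions and quoted results

We work in $\infty$-categories. Tensor products of complexes are derived, and gradings are cohomological. For a complex $N$ we write $N/p=N\otimes\mathbb F_p$. The ordinary quotient of a ring is written $S/pS$. A strictly commutative dg algebra is regarded as an $E_\infty$-algebra in the usual way.

For a space $Y$ and $A\in\mathrm{CAlg}_{\mathbb Z}$, put
$$Y(A)=\mathrm{Map}_{\mathrm{CAlg}_{\mathbb Z}}(\mathbb Z^Y,A).$$
Evaluation at points gives a natural map $\eta\colon Y\to Y(A)$. If $Y$ has finite type, then $S^Y\simeq\mathbb Z^Y\otimes S$. Since $S^X=\lim_XS$, we get
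$$\mathrm{Map}_{\mathrm{CAlg}_S}(S^Y,S^X)\simeq\mathrm{Map}(X,Y(S)).\tag{2.1}$$
Under (2.1), the cochain functor is composition with $\eta$.

We use the following known results.

**(F1)** (Eilenberg–Moore [EM].) The functor $Y\mapsto\mathbb Z^Y$ takes a homotopy pullback of finite type spaces over a simply connected base to a pushout in $\mathrm{CAlg}_{\mathbb Z}$.

**(F2)** (Cartan, Serre.) For $n\ge1$, the algebra $\mathbb Q^{K(\mathbb Z,n)}$ is the free $E_\infty$-$\mathbb Q$-algebra on the fundamental class, and
$$\operatorname{colim}_k\mathbb F_p^{K(\mathbb Z/p^k,n)}\simeq\mathbb F_p^{K(\mathbb Z,n)}.$$

**(F3)** (Mandell [M1, §6]; see also [L2, §2.2].) The cohomology of an $E_\infty$-$\mathbb F_p$-algebra has a stable additive operation $P^0$ of degree zero, defined using the $p$th extended power. It is $x\mapsto x^p$ on $H^0$ and vanishes in negative degrees. For $n\ge1$, the algebra $\mathbb F_p^{K(\mathbb Z/p,n)}$ is the pushout of
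$$\mathbb F_p\xleftarrow{\,x\mapsto0\,}\mathrm{Free}(x)\xrightarrow{\,x\mapsto x-P^0x\,}\mathrm{Free}(x),\qquad |x|=n.$$

**(F4)** ([MP, Chapters 3–4].) Every $Y\in\mathcal N$ is the limit of a tower in which $Y_0=*$ and $Y_{k+1}$ is the fibre of a map $Y_k\to K(G_k,n_k+1)$. Here $G_k$ is finitely generated abelian, $n_k\ge1$, and $n_k\to\infty$.

**(F5)** ([L1, Proposition 2.2.1.9].) Let $\mathcal C$ be a stable presentably symmetric monoidal $\infty$-category. Let $\mathcal T$ be a localizing subcategory that is generated by a set and is a tensor ideal. Call $B$ *local* if $\mathrm{RHom}(T,B)=0$ for all $T\in\mathcal T$. Then the localization $L$ onto the local objects induces a localization of $\mathrm{CAlg}(\mathcal C)$. In particular, if an algebra map $A\to A'$ has cofibre in $\mathcal T$ and $B$ is a local algebra, then $\mathrm{Map}(A',B)\simeq\mathrm{Map}(A,B)$.

## 3. Which coefficient rings work

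Call a perfect complex $V$ of abelian groups *connected* if $\pi_iV=0$ for $i\le0$. For such $V$, put $K(V)=\Omega^\infty V$. The fundamental class $V^\vee\to\mathbb Z^{K(V)}$ gives natural pointed maps
$$K(V)\xrightarrow{\ \eta\ }K(V)(A)\longrightarrow\Omega^\infty(V\otimes A).\tag{3.1}$$
Their composite is induced by the unit of $A$.

**Lemma 3.1.** *There are a limit-preserving functor $\mathcal I\colon\mathrm{CAlg}_{\mathbb Z}\to D(\mathbb Z)$, natural maps $\mathbb Z\to\mathcal I(A)\to A$, and natural equivalences*
$$K(V)(A)\simeq\Omega^\infty(V\otimes\mathcal I(A)),$$
*under which these maps induce (3.1). If $A$ is a $\mathbb Q$-algebra, then $\mathcal I(A)\simeq A$.*

*Proof.* The functor $V\mapsto K(V)(A)$ sends $0$ to a point. By (F1), it preserves pullbacks $V'\times_VV''$ with $K(V)$ simply connected. So for any perfect $V$, the spaces $K(V[n])(A)$ for $n\gg0$ form a spectrum. This spectrum is an exact functor of $V$, and its zeroth space is $K(V)(A)$ when $V$ is connected.

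The assignment $N\mapsto(-\otimes N)$ is an equivalence from $D(\mathbb Z)$ to the $\infty$-category of exact functors $\mathrm{Perf}(\mathbb Z)\to\mathrm{Sp}$. This defines $\mathcal I(A)$, and (3.1) defines the two maps. Limits are preserved because each $K(V)(-)$ is corepresentable. The last assertion follows from (F2). ∎

**Lemma 3.2.** *The map $\mathrm{RHom}(\mathbb Q,\mathcal I(A))\to\mathrm{RHom}(\mathbb Q,A)$ is an equivalence.*

*Proof.* The class of algebras for which this holds is closed under limits and contains the $\mathbb Q$-algebras.

Let $B$ be a $\mathbb Z/p^r$-algebra. By (F2), the map $\operatorname{colim}_k\mathbb Z^{K(\mathbb Z/p^k,n)}\to\mathbb Z^{K(\mathbb Z,n)}$ is an equivalence modulo $p$, hence modulo $p^r$. Therefore
$$\mathcal I(B)\simeq\lim_k\ \mathcal I(B)\otimes\mathbb Z/p^k .$$
So both sides vanish for $B$.

Finally, any $A$ is the pullback $\hat A\times_{\hat A\otimes\mathbb Q}(A\otimes\mathbb Q)$, where $\hat A=\prod_p\lim_rA\otimes\mathbb Z/p^r$. ∎

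**Lemma 3.3.** *For a commutative ring $S$, the complex $\mathcal I(S)/p$ has cohomology only in degrees $0$ and $1$. These groups are the kernel and cokernel of*
$$\wp\colon S/pS\to S/pS,\qquad\wp(x)=x-x^p.$$
*The map $\mathbb F_p\to H^0(\mathcal I(S)/p)$ sends $1$ to $1$.*

*Proof.* Put $J(A)=\mathcal I(A)/p$. This functor preserves limits, and its spaces are $K(\mathbb Z/p,n)(A)$. It vanishes on $\mathbb Z[1/p]$-algebras, since $K(\mathbb Z/p,n)$ is $\mathbb Z[1/p]$-acyclic. The pullback $S\simeq S^\wedge_p\times_{S^\wedge_p[1/p]}S[1/p]$ therefore gives
$$J(S)\simeq\lim_rJ(S\otimes\mathbb Z/p^r).$$

For an $\mathbb F_p$-algebra $B$, (F3) gives natural exact sequences
$$0\to\operatorname{coker}(1-P^0\mid H^{i-1}B)\to H^iJ(B)\to\ker(1-P^0\mid H^iB)\to0.\tag{3.2}$$
In a trivial square-zero extension $B\oplus N$, the multiplication is null on the $p$th extended power of $N$. So $P^0$ vanishes on $H^*N$. By (3.2), the map $J(B)\to J(B\oplus N)$ is an equivalence.

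Take $B=S\otimes\mathbb F_p$. The square-zero extension $\mathbb Z/p^{r+1}\to\mathbb Z/p^r$ is a pullback of $\mathbb F_p\to\mathbb F_p\oplus\mathbb F_p[1]$. Hence $S\otimes\mathbb Z/p^{r+1}\to S\otimes\mathbb Z/p^r$ is a pullback of $B\to B\oplus B[1]$, and $J$ takes it to an equivalence. Thus $J(S)\simeq J(B)$.

The cohomology of $B$ lies in degrees $-1$ and $0$. The operator $1-P^0$ is the identity in degree $-1$ and is $\wp$ in degree $0$. Now apply (3.2). The right-hand map in (3.2) is evaluation on the fundamental class, which gives the last assertion. ∎

**Theorem 3.4.** *For a commutative ring $S$, the following are equivalent.*

1. *The functor $Y\mapsto S^Y$ from $\mathcal N^{\mathrm{op}}$ to $\mathrm{CAlg}_S$ is fully faithful.*
2. *The map $\eta\colon Y\to Y(S)$ is an equivalence for all $Y\in\mathcal N$.*
3. *The map $\mathbb Z\to\mathcal I(S)$ is an equivalence.*
4. *Both of the following hold:*
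   - *(a) for every prime $p$, the sequence $0\to\mathbb F_p\to S/pS\xrightarrow{\wp}S/pS\to0$ is exact;*
   - *(b) $\mathrm{Hom}(\mathbb Q,S/\mathbb Z)=\mathrm{Ext}(\mathbb Q,S/\mathbb Z)=0$.*

Condition (a) implies that $\mathbb Z\to S$ is injective, and $S/\mathbb Z$ denotes the additive quotient.

*Proof.* The equivalence of (1) and (2) follows from (2.1), since the point lies in $\mathcal N$. Taking $Y=K(\mathbb Z,n)$ for all $n$ shows that (2) implies (3).

Assume (3). By Lemma 3.1, $\eta$ is an equivalence for $K(G,n)$ whenever $G$ is finitely generated abelian. Take a tower as in (F4). By (F1), $Y_{k+1}(S)$ is the fibre of $Y_k(S)\to K(G_k,n_k+1)(S)$. By induction, $\eta$ is an equivalence for each $Y_k$. Since $n_k\to\infty$, we have $\mathbb Z^Y\simeq\operatorname{colim}\mathbb Z^{Y_k}$. Hence $Y(S)\simeq\lim Y_k(S)\simeq Y$, which is (2).

Let $N$ be the cofibre of $\mathbb Z\to\mathcal I(S)$. If $N/p=0$ for all $p$, then $N$ is rational and $N\simeq\mathrm{RHom}(\mathbb Q,N)$. So $N=0$ if and only if all the $N/p$ and $\mathrm{RHom}(\mathbb Q,N)$ vanish. By Lemmas 3.3 and 3.2, these are conditions (a) and (b). ∎

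**Remark 3.5.** Every such ring has at least continuum many elements. Indeed, (b) says that $S/\mathbb Z$ is the product of its derived $p$-completions. By (a), we have $S/pS\ne\mathbb F_p$, so every factor is nonzero.

## 4. The ring $\Lambda$

Let $W_p=W(\overline{\mathbb F}_p)$ and $K_p=W_p[1/p]$. For an indeterminate $u$, define
$$H_p=\Big\{\sum_{n\ge0}a_n\frac{u^n}{n!}:a_n\in W_p\Big\},\qquad H=\prod_pH_p,$$
$$\mathbb K=(H\otimes\mathbb Q)[u^{-1}]\subset\prod_pK_p(\!(u)\!).$$
The variable $u$ is needed only for Theorem B. The ring $\mathbb K$ has the cardinality $\mathfrak c$ of the continuum. It contains the finite adèles $\mathbb A=\hat{\mathbb Z}\otimes\mathbb Q$, and
$$\mathbb A=\mathbb K\cap\prod_p\mathbb Q_p.\tag{4.1}$$
To see this, suppose $a\in\prod_p\mathbb Q_p$ and $mu^ka\in H$ for some $m\geq 1$. Then $m\,k!\,a_p\in W_p\cap\mathbb Q_p=\mathbb Z_p$ for every $p$.

**Lemma 4.1.** *Let $F\subset\mathbb K$ be a $\mathbb Q$-subalgebra with $|F|<\mathfrak c$ and $F\cap\mathbb A=\mathbb Q$. Let $y\in\mathbb K\setminus(F+\mathbb A)$. Then there is $x\in\hat{\mathbb Z}$ such that $P(x+y)\notin\mathbb A$ for every nonconstant $P\in F[T]$. In particular, $F[x+y]$ is a polynomial ring over $F$, and $F[x+y]\cap\mathbb A=\mathbb Q$.*

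*Proof.* Let $P=a_nT^n+a_{n-1}T^{n-1}+\cdots$ with $n\ge1$ and $a_n\ne0$. We claim that $P(T+y)\notin\mathbb A[T]$. Otherwise the leading coefficient gives $a_n\in F\cap\mathbb A=\mathbb Q$. The next coefficient gives $a_{n-1}+na_ny\in\mathbb A$. Dividing by the nonzero rational number $na_n$, we get $y\in F+\mathbb A$, a contradiction.

By (4.1), there is a prime $p=p(P)$ for which the $p$-component $P_p(T+y_p)$ has a coefficient outside $\mathbb Q_p$. Choose a $\mathbb Q_p$-linear map $K_p(\!(u)\!)\to\mathbb Q_p$ that kills $\mathbb Q_p$ but not this coefficient. Applying it coefficientwise gives a nonzero polynomial. Hence the set
$$E_P=\{z\in\mathbb Z_p:P_p(z+y_p)\in\mathbb Q_p\}$$
is finite.

There are fewer than $\mathfrak c$ polynomials $P$. So for each prime $p$ we can choose $x_p\in\mathbb Z_p$ outside all the sets $E_P$ with $p(P)=p$. Take $x=(x_p)_p$. ∎

**Proposition 4.2.** *There is a subring $F\subset\mathbb K$, polynomial over $\mathbb Q[u^{\pm1}]$, with $F\cap\mathbb A=\mathbb Q$ and $F+\mathbb A=\mathbb K$.*

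*Proof.* Enumerate $\mathbb K$ as $(y_\alpha)_{\alpha<\mathfrak c}$, and put $F_0=\mathbb Q[u^{\pm1}]$. If $y_\alpha\in F_\alpha+\mathbb A$, put $F_{\alpha+1}=F_\alpha$. Otherwise put $F_{\alpha+1}=F_\alpha[x+y_\alpha]$, with $x$ from Lemma 4.1. Take unions at limit ordinals. For $\alpha<\mathfrak c$ we have $|F_\alpha|\le|\alpha|+\aleph_0<\mathfrak c$, so the lemma applies at every step. Let $F$ be the union of all the $F_\alpha$. ∎

Define
$$\Lambda=F\cap H.$$
The ring $F$ is polynomial over $\mathbb Q[u^{\pm1}]$ on at most $\mathfrak c$ variables. So it embeds in $\mathbb R$, and so does $\Lambda$. The map $t\mapsto u$ makes $\Lambda$ a $\Gamma$-algebra.

Since $\mathbb A=\mathbb Q+\hat{\mathbb Z}$, we have $F+\hat{\mathbb Z}=\mathbb K$. It follows that
$$\Lambda+\hat{\mathbb Z}=H,\qquad\Lambda\cap\hat{\mathbb Z}=\mathbb Z,\tag{4.2}$$
and that there is an exact sequence of $\Gamma$-modules
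$$0\to\Lambda\to F\oplus H\to\mathbb K\to0.\tag{4.3}$$

*Proof of Theorem A.* By (2.1), it suffices to check conditions (a) and (b) of Theorem 3.4.

By (4.2), $H/\Lambda\cong\hat{\mathbb Z}/\mathbb Z$, which is a rational vector space. Hence
$$\Lambda/p\Lambda\cong H/pH=\overline{\mathbb F}_p\oplus\mathfrak m,$$
where $\mathfrak m$ consists of the series with zero constant term. For $n\ge1$, the element $\gamma_n^p$ is divisible by $p$. Frobenius is additive and continuous for the filtration by order of vanishing, so it kills $\mathfrak m$. Thus $\wp$ is the identity on $\mathfrak m$. On $\overline{\mathbb F}_p$ it is surjective with kernel $\mathbb F_p$. This proves (a).

Also by (4.2), $\Lambda/\mathbb Z\cong H/\hat{\mathbb Z}$. The groups $H$ and $\hat{\mathbb Z}$ are products of $p$-adically complete groups, for varying $p$. So $\mathrm{RHom}(\mathbb Q,-)$ vanishes on both. This proves (b). ∎

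## 5. The essential image

Say that a complex has *type $\ge m$* if it is equivalent to a complex of finitely generated free abelian groups in degrees $\ge m$. Equivalently, its cohomology is finitely generated in each degree, zero below degree $m$, and torsion-free in degree $m$.

**Theorem 5.1.** *An algebra $A\in\mathrm{CAlg}_\Lambda$ is equivalent to $\Lambda^Y$ for a simply connected space $Y$ of finite type if and only if both of the following hold:*

1. *the cofibre of $\mathbb Z\to\mathcal I(A)$ has type $\ge2$;*
2. *the map $\mathcal I(A)\otimes\Lambda\to A$ is an equivalence.*

*Proof.* Since $\mathcal I$ preserves limits, $\mathcal I(\Lambda^Y)\simeq\mathbb Z^Y$. This gives necessity.

Conversely, assume (1) and (2). For a map $f\colon\Lambda^Y\to A$, with $Y$ simply connected of finite type, let $Q_f$ be the cofibre of $\mathcal I(f)\colon\mathbb Z^Y\to\mathcal I(A)$. When $Y$ is a point, $Q_f$ has type $\ge2$.

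Suppose that $Q_f$ has type $\ge m$, where $m\ge2$. A complex of abelian groups splits as the sum of its shifted cohomology groups. Let $U$ be a summand of $Q_f$ consisting of $H^m$ and the torsion in $H^{m+1}$. Then $Q_f/U$ has type $\ge m+1$, and $U\simeq G^\vee[-m]$ for a finitely generated abelian group $G$.

The map $U\to Q_f$ amounts to a map $U[-1]\to\mathbb Z^Y$ together with a nullhomotopy in $\mathcal I(A)$. By Lemma 3.1, this is a map $k\colon Y\to K(G,m+1)$ together with a path from $f\circ k^*$ to the base point of $K(G,m+1)(A)$. Let $Y'$ be the fibre of $k$. By (F1), the path extends $f$ to a map $f'\colon\Lambda^{Y'}\to A$.

Let $D$ be the cofibre of $\mathbb Z^Y\to\mathbb Z^{Y'}$. By construction, $U\to Q_f$ factors through a map $U\to D$. Up to a shift, this map is dual to the map $C_*(Y,Y')\to G[m+1]$ defined by $k$.

The fibre of $Y'\to Y$ is $K(G,m)$, and we have $H_1(Y)=0$ and $H_{m+1}(K(G,m))=0$. The relative Serre spectral sequence therefore gives $H_i(Y,Y')=0$ for $i\le m$ and for $i=m+2$. By the relative Hurewicz theorem, $k$ induces an isomorphism $H_{m+1}(Y,Y')\cong G$. So $D/U$ has type $\ge m+2$. Consequently
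$$Q_{f'}=\operatorname{cofib}(D/U\to Q_f/U)$$
has type $\ge m+1$.

Iterating gives a tower $(Y_m)$ with successive fibres $K(G_m,m)$. Its limit $Y$ is simply connected of finite type, and its cochains are the colimit of those of the $Y_m$. The resulting map $f\colon\Lambda^Y\to A$ has $Q_f=0$. By (2), it is an equivalence. ∎

## 6. Modules over the divided power algebra

Give $\gamma_w$ weight $w$. Regard $\mathbb Z$ as a $\Gamma$-module on which $\gamma_w$ acts by zero for $w>0$. The graded dual of $\Gamma$ is $\mathbb Z[s]$, where $s^k$ has weight $-k$ and
$$\gamma_i\cdot s^k=\binom ki s^{k-i}.$$

**Lemma 6.1.** *We have $\mathbb Z\otimes_\Gamma\mathbb Z[s]\simeq\mathbb Q[1]$, concentrated in weight $1$.*

*Proof.* We first reduce modulo $p$. The elements $\gamma_i$ with $i<p^r$ span a subring $R_r\subset\Gamma_{\mathbb F}_p$, and these subrings exhaust $\Gamma_{\mathbb F}_p$. For $m\ge1$ and $i<p^r$, Lucas's theorem gives
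$$\binom{mp^r-1}{i}\not\equiv0\pmod p.$$
So $\mathbb F_p[s]$ is free over $R_r$ on the elements $s^{mp^r-1}$. Hence $\mathbb F_p\otimes_{R_r}\mathbb F_p[s]$ is concentrated in weights $\le1-p^r$. The colimit over $r$ is therefore zero.

Thus $\mathbb Z\otimes_\Gamma\mathbb Z[s]$ vanishes modulo every prime, and so equals its rationalization. Over $\Gamma_{\mathbb Q}=\mathbb Q[t]$, it is computed by the Koszul complex
$$e\,\mathbb Q[s]\xrightarrow{\ d/ds\ }\mathbb Q[s],$$
where $e$ has degree $-1$ and weight $1$. Its only cohomology is $\mathbb Qe$. ∎

Let $\mathcal D_S$ be the derived $\infty$-category of $\Gamma_S$-modules graded by weights $w\ge0$. Let $S(w)$ denote $S$ placed in weight $w$. The functor
$$j\colon D(S)\to\mathcal D_S,\qquad jV=V\otimes\Gamma,$$
is symmetric monoidal, with right adjoint $N\mapsto N_0$. Since $(jV)_0=V$, it is fully faithful on modules and on algebras.

**Lemma 6.2.**

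1. *For all $V\in D(S)$ and $w\ge0$, we have $\mathrm{RHom}_{\mathcal D_S}(S(w),jV)=0$.*
2. *In ungraded modules, $\mathrm{RHom}_\Gamma(\mathbb Z,\Lambda)=0$.*

*Proof.* For (1), extension of scalars reduces us to $S=\mathbb Z$. The module $jV$ is the graded $\mathrm{Hom}_{\mathbb Z}(\mathbb Z[s],V)$. By adjunction, the complex in question is
$$\mathrm{RHom}_{\mathbb Z}\big((\mathbb Z\otimes_\Gamma\mathbb Z[s])_{-w},V\big).$$
This vanishes by Lemma 6.1.

For (2), use (4.3). The element $t$ acts by zero on $\mathbb Z$ and invertibly on $F$ and $\mathbb K$. So $\mathrm{RHom}_\Gamma(\mathbb Z,-)$ vanishes on $F$ and $\mathbb K$. Put $W=\prod_pW_p$. Then $H=\mathrm{Hom}_{\mathbb Z}(\mathbb Z[s],W)$ as a $\Gamma$-module, so
$$\mathrm{RHom}_\Gamma(\mathbb Z,H)\simeq\mathrm{RHom}_{\mathbb Z}(\mathbb Q[1],W)=0.\qquad∎$$

Let $\mathcal T\subset\mathcal D_S$ be the localizing subcategory generated by the $S(w)$. It is a tensor ideal, because it is closed under tensoring with the free modules, which generate $\mathcal D_S$. Let $L$ be the associated localization. By Lemma 6.2, every $jV$ is local.

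Let $\mathcal D^+_S$ consist of those $N$ with $H^q(N)_w=0$ for $q>w$. It is generated under colimits by the free modules on one generator of degree $q$ and weight $w\ge q$. So it contains the unit and is closed under tensor products. Its inclusion has a right adjoint $\tau$, given by
$$(\tau N)_w=\tau^{\le w}N_w.$$
This adjunction passes to algebras.

**Proposition 6.3.** *For every $N\in\mathcal D_S$, the cofibre of $\tau N\to N$ lies in $\mathcal T$. For $C,C'\in\mathrm{CAlg}_S$, we have $L\tau jC\simeq jC$, and the maps of algebra mapping spaces*
$$\mathrm{Map}(C,C')\to\mathrm{Map}(\tau jC,\tau jC')\to\mathrm{Map}(\tau jC,jC')$$
*are equivalences.*

*Proof.* Let $Q$ be the cofibre. Then $H^q(Q)$ is concentrated in weights $0\le w<q$. So it vanishes for $q\le0$. For $q>0$ it is a finite extension of modules concentrated in a single weight, and hence lies in $\mathcal T$. Therefore each $\tau^{\le q}Q$ lies in $\mathcal T$, and so does their colimit $Q$.

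Since $jC$ is local, $L\tau jC\simeq jC$. The second displayed map is an equivalence by adjunction. The composite is an equivalence by (F5) and the full faithfulness of $j$. ∎

## 7. Divided power forms

Let $V_n$ be the free $S$-module on $x_0,\dots,x_n$, and put $t=\sum x_i$. The $V_n$ form a simplicial module, with $\theta^*x_i=\sum_{\theta(k)=i}x_k$. Writing $\Gamma^k$ for the $k$th divided power functor, set
$$\nabla^{q,w}_n=\Gamma^{w-q}(V_n)\otimes_S\textstyle\bigwedge^q(V_n/St).$$
This is zero unless $0\le q\le w$. We call $q$ the degree and $w$ the weight, and write $dx$ for the image of $x$ in $V_n/St$.

With the differential $d\gamma_k(x)=\gamma_{k-1}(x)\,dx$, the sum $\nabla_\bullet=\bigoplus\nabla_\bullet^{q,w}$ is a simplicial commutative dg $\Gamma_S$-algebra. Define
$$\Omega_S(X)^q=\mathrm{Hom}_{\mathrm{sSet}}\Big(X,\bigoplus_w\nabla^{q,w}_\bullet\Big),\qquad \Omega^{\mathrm{gr}}_S(X)^q_w=\mathrm{Hom}_{\mathrm{sSet}}(X,\nabla^{q,w}_\bullet).$$
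The first is the algebra of [SPS, §10]. Let $Z^{q,w}_\bullet\subset\nabla^{q,w}_\bullet$ be the closed forms. The next lemma is classical [Ca, Mi].

**Lemma 7.1.**

1. *The unit $\Gamma_S\to\nabla_n$ is a quasi-isomorphism.*
2. *The simplicial module $\nabla^{q,w}_\bullet$ is contractible for $q<w$.*
3. *For $0\le q\le w$, the space $Z^{q,w}_\bullet$ is a $K(S,q)$, and $d\colon\nabla^{q-1,w}_\bullet\to Z^{q,w}_\bullet$ is a Kan fibration.*

*Proof.* Use the basis $t,x_1,\dots,x_n$ of $V_n$. Then $\nabla_n$ is the tensor product of $\Gamma_S$ with $n$ copies of the complex with basis $\gamma_k(x)$, $\gamma_k(x)dx$. That complex is homotopy equivalent to $S$. This proves (1).

The simplicial module $V_\bullet$ is the $0$-coskeleton of $S$, so its identity is simplicially homotopic to zero. Levelwise functors preserve simplicial homotopies. Hence the same holds for $\Gamma^k(V_\bullet)$ when $k>0$, and for its tensor product with any simplicial module. This proves (2).

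For (3), $Z^{0,w}_\bullet$ is constant with value $S$. For $0<q\le w$, use induction and the exact sequence
$$0\to Z^{q-1,w}_\bullet\to\nabla^{q-1,w}_\bullet\to Z^{q,w}_\bullet\to0.$$
A surjection of simplicial groups is a Kan fibration. ∎

By (2) and (3), a map $X\to Z^{q,w}_\bullet$ is nullhomotopic exactly when it lifts along $d$. The same holds after summing over $w\ge q$. Therefore
$$H^q(\Omega^{\mathrm{gr}}_SX)_w=[X,Z^{q,w}_\bullet],\qquad H^q(\Omega_SX)=H^q\Big(X;\bigoplus_{w\ge q}S\Big).\tag{7.1}$$
In particular, both functors take weak equivalences to quasi-isomorphisms. If $X$ has finite type, its cohomology commutes with direct sums of coefficients. In that case $\bigoplus_w\Omega^{\mathrm{gr}}_S(X)_w\to\Omega_S(X)$ is a quasi-isomorphism.

The following is a graded analogue of the décalage description in [FC].

**Proposition 7.2.** *There is a natural equivalence $\Omega^{\mathrm{gr}}_S(X)\simeq\tau j(S^X)$ in $\mathrm{CAlg}(\mathcal D_S)$.*

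*Proof.* The algebra $\Omega^{\mathrm{gr}}_S(X)$ is the strict limit of the weight-graded algebras $\nabla_n$ over the simplices $\Delta^n\to X$. By Lemma 7.1(1), there are natural algebra maps
$$\Omega^{\mathrm{gr}}_S(X)\longrightarrow\operatorname*{holim}_{\Delta^n\to X}\nabla_n\xleftarrow{\ \simeq\ }\operatorname*{holim}_{\Delta^n\to X}\Gamma_S\simeq j(S^X).$$

Fix a weight $w$, and filter by form degree. The filtration is finite. For $q<w$, Lemma 7.1(2) shows that the restrictions $\nabla^{q,w}_n\to\mathrm{Hom}(\partial\Delta^n,\nabla^{q,w}_\bullet)$ are surjective. So the diagram of these groups is Reedy fibrant, and its limit over the simplices of $X$ is its homotopy limit [Hi, §15.10].

For $q=w$, the limit and the homotopy limit differ by higher derived limits, which contribute only in total degrees $>w$. Thus, in weight $w$, the cofibre of the first displayed map lies in degrees $>w$, while its source lies in degrees $\le w$. This identifies the source with the truncation. ∎

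*Proof of Theorem C.* Propositions 7.2 and 6.3 give $(L\Omega^{\mathrm{gr}}_SX)_0\simeq S^X$ and the equivalence of mapping spaces. For $S=\Lambda$, apply Theorem A. ∎

*Proof of Theorem B.* Summing over weights is a colimit-preserving symmetric monoidal functor $\mathcal D_{\mathbb Z}\to D(\Gamma)$. Since $Y$ has finite type, Propositions 7.2 and 6.3 give a natural map of $E_\infty$-$\Gamma$-algebras
$$\Omega(Y)\to\mathbb Z^Y\otimes\Gamma$$
whose cofibre lies in the localizing subcategory generated by $\mathbb Z$. That subcategory is a tensor ideal, because the unit generates $D(\Gamma)$. By Lemma 6.2(2), $\Lambda$ is local for it. So (F5) and Theorem A give
$$\mathrm{Map}_{\mathrm{CAlg}_\Gamma}(\Omega(Y),\Lambda)\simeq\mathrm{Map}_{\mathrm{CAlg}_\Gamma}(\mathbb Z^Y\otimes\Gamma,\Lambda)\simeq Y(\Lambda)\simeq Y.\tag{7.2}$$

Now suppose that $\Omega(X)$ and $\Omega(Y)$ are quasi-isomorphic as commutative dg rings. This gives an equivalence $f$ between them in $\mathrm{CAlg}_{\mathbb Z}$. Both have connective cover $H^0=\Gamma$, so $f$ is semilinear for a ring automorphism $\sigma$ of $\Gamma$.

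Extending $\sigma$ to $\mathbb Q[t]$ shows that $\sigma(t)=at+b$. Since $\sigma$ and $\sigma^{-1}$ preserve $\Gamma$, we have $a=\pm1$. The constant term $b^n/n!$ of $\sigma(\gamma_n)$ is an integer for every $n$, so $b=0$.

Multiplication by $(-1)^w$ in weight $w$ is an automorphism of the dg ring $\Omega(X)$ that sends $t$ to $-t$. After composing with it if necessary, we may assume that $\sigma$ is the identity. Then $f$ is an equivalence of $E_\infty$-$\Gamma$-algebras, and (7.2) gives $X\simeq Y$.

The converse follows from (7.1). ∎

There is no conflict with the Steenrod obstruction. The algebra $\Omega(Y)$ is not equivalent to the cochains of $Y$. The cochains are obtained from the forms by a localization that does not preserve strict commutativity.

## 8. An integral nonabelian de Rham theorem

For a strictly commutative weight-graded dg $\Gamma$-algebra $M$, define its *realization* over $S$ to be the simplicial set
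$$\langle M\rangle_S=\mathrm{Hom}(M,\nabla_\bullet),$$
where $\nabla_\bullet$ has coefficients in $S$. Then
$$\mathrm{Hom}(M,\Omega^{\mathrm{gr}}_SX)=\mathrm{Hom}_{\mathrm{sSet}}(X,\langle M\rangle_S),\tag{8.1}$$
and concordance corresponds to simplicial homotopy.

**Theorem 8.1.** *For every $C\in\mathrm{CAlg}_{\mathbb Z}$ there is a Sullivan algebra $M$ such that, for every commutative ring $S$, the simplicial set $\langle M\rangle_S$ is a Kan complex equivalent to $\mathrm{Map}_{\mathrm{CAlg}_{\mathbb Z}}(C,S)$. If $H^*(C)$ is countable, then $M$ can be chosen countably generated.*

*Proof.* Mapping spaces of algebras are formed in $\mathrm{CAlg}(\mathcal D_{\mathbb Z})$. Write $\mathrm{Free}$ for the free $E_\infty$-algebra and $\mathrm{Sym}$ for the free strict algebra.

Given a strict algebra $M$ and an $E_\infty$-map $\phi\colon A\to M$, consider
$$\mathrm{Hom}(M,\nabla_n)\to\mathrm{Map}(A,\nabla_n)\xleftarrow{\ \simeq\ }\mathrm{Map}(A,\Gamma_S).$$
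Geometric realization in $n$ gives a map $\rho\colon\langle M\rangle_S\to\mathrm{Map}(A,\Gamma_S)$, natural in $\phi$. Call $\phi$ *good* if, for every $S$, the source of $\rho$ is a Kan complex and $\rho$ is an equivalence.

Call a dg $\Gamma$-module $P$ *admissible* if it has zero differential and is free on generators of bidegrees $(q,w)$ with $q\le w$. Let $\mathrm cP$ be its cone.

*Step 1. For admissible $P$, the maps $\mathrm{Free}\,P\to\mathrm{Sym}\,P$ and $\mathrm{Free}\,\mathrm cP\to\mathrm{Sym}\,\mathrm cP$ are good, and $\langle\mathrm{Sym}\,\mathrm cP\rangle_S\to\langle\mathrm{Sym}\,P\rangle_S$ is a Kan fibration.*

For a dg module $N$, the map $\rho$ associated to $\mathrm{Free}\,N\to\mathrm{Sym}\,N$ is
$$\mathrm{Hom}(N,\nabla_\bullet)\to\mathrm{Map}_{\mathcal D_{\mathbb Z}}(N,\Gamma_S).$$
Both sides take sums to products. So we may assume that $P$ has one generator, of bidegree $(q,w)$. The restriction map is then $\nabla^{q-1,w}_\bullet\to Z^{q,w}_\bullet$, which is a Kan fibration by Lemma 7.1. For $N=\mathrm cP$, both sides of $\rho$ are contractible.

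For $N=P$, the map $\rho$ is $Z^{q,w}_\bullet\to\Omega^\infty S[q]$. If $q<0$, both sides are points. If $q=0$, it is the identity of $S$. If $q>0$, the sequence $P\to\mathrm cP\to P[1]$ identifies the induced map on loop spaces with the map for $(q-1,w)$. Both sides are connected, so $\rho$ is an equivalence by induction.

*Step 2. A cell structure.*

Put $A=\tau jC$. Choose an admissible $P$ and a map $A_0=\mathrm{Free}\,P\to A$ that is surjective on cohomology.

Suppose we have $A_i\to A$ with $A_i\in\mathcal D^+_{\mathbb Z}$. The kernel of $H^*A_i\to H^*A$ lies in bidegrees $q\le w$. So we can choose an admissible $P_i\to A_i$ whose image on cohomology is that kernel. Put
$$A_{i+1}=A_i\otimes_{\mathrm{Free}\,P_i}\mathrm{Free}\,\mathrm cP_i ,$$
and extend the map to $A$ by choosing a nullhomotopy. Since $\mathcal D^+_{\mathbb Z}$ is closed under colimits and tensor products, it contains $A_{i+1}$.

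By construction, $\operatorname{colim}A_i\simeq A$. Countability of cohomology is preserved by countable colimits and by tensor products over $\Gamma$. So if $H^*C$ is countable, each stage needs only countably many generators.

*Step 3. The same cells, attached strictly.*

Put $M_0=\mathrm{Sym}\,P$. By Step 1, the map $A_0\to M_0$ is good. Given a good map $A_i\to M_i$, represent the composite $P_i\to A_i\to M_i$ by a chain map. Define $M_{i+1}$ as the strict pushout of
$$M_i\leftarrow\mathrm{Sym}\,P_i\to\mathrm{Sym}\,\mathrm cP_i .$$
This freely adjoins generators whose differentials lie in $M_i$.

The span defining $A_{i+1}$ maps to this span, so we obtain a compatible map $A_{i+1}\to M_{i+1}$. By Step 1, $\langle M_{i+1}\rangle_S$ is a pullback along a Kan fibration, hence a homotopy pullback. Thus $\rho$ for $A_{i+1}\to M_{i+1}$ is a map of homotopy pullbacks that is an equivalence at the other three corners. So this map is good, and $\langle M_{i+1}\rangle_S\to\langle M_i\rangle_S$ is a Kan fibration.

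The union $M=\bigcup M_i$ is a Sullivan algebra. Its realization is the limit of this tower of fibrations, so it is a Kan complex. By Proposition 6.3,
$$\langle M\rangle_S\simeq\lim_i\mathrm{Map}(A_i,\Gamma_S)\simeq\mathrm{Map}(\tau jC,jS)\simeq\mathrm{Map}_{\mathrm{CAlg}_{\mathbb Z}}(C,S).\qquad∎$$

*Proof of Theorem D.* For $Y\in\mathcal N$, apply Theorem 8.1 to $C=\mathbb Z^Y$. Then $\langle M\rangle_\Lambda$ is a Kan complex equivalent to $Y(\Lambda)\simeq Y$. Now use (8.1).

For a spectrum $E$, let $Y$ be the identity component of $\Omega^\infty\Sigma^{n+1}E$. It is simple and has finitely generated homotopy groups, so it lies in $\mathcal N$. Take $C=\mathbb Z\otimes_{\mathbb Z^Y}\mathbb Z$, which has countable cohomology. Then $\mathrm{Map}(C,\Lambda)$ is the loop space of $Y(\Lambda)\simeq Y$, which is $\Omega^\infty\Sigma^nE$. ∎

The algebra $M$ attached to $Y$ is defined over $\Gamma$ and does not depend on $\Lambda$. By Theorem 8.1 and the theorems of Sullivan and Mandell, the same equations give the rationalization of $Y$ when solved over $\mathbb Q$, and its $p$-completion when solved over $\overline{\mathbb F}_p$.

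## 9. Consequences for field theories

By [SPS, §10], degree $n$ topological field theories of dimension $0|1$ over $X$ are the closed $n$-forms in $\Omega_S(X)$. That paper ends by asking whether the ring $H^*(X;S)$ can be recovered from their concordance classes. Theorem C recovers the whole $E_\infty$ cochain algebra from the forms. Here is a direct construction of the ring from concordance classes alone.

Let $T^n_w$ be the group of concordance classes of degree $n$ theories that are homogeneous of weight $w$. Each $\gamma_i$ is a field theory pulled back from the point, and it acts by multiplication. Call a sequence $a=(a_w)_{w\ge n}$, with $a_w\in T^n_w$, *coherent* if
$$\gamma_i\,a_w=\binom{w+i}{i}a_{w+i}\qquad\text{for all }i\geq 0\text{ and }w\geq n.$$

**Corollary 9.1.** *Coherent sequences of degree $n$ form a group naturally isomorphic to $H^n(X;S)$. The cup product of $a$ and $b$ is the unique coherent sequence $c$ with*
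$$a_v\,b_w=\binom{v+w}{v}c_{v+w}\qquad\text{for all }v\geq |a|\text{ and }w\geq |b|.$$

*Proof.* By (7.1) and Proposition 7.2, we have $T^n_w=H^n(X;S)\gamma_w$ for $w\ge n$, compatibly with products. Write $a_w=\alpha_w\gamma_w$. Coherence says that $\binom Nw(\alpha_w-\alpha_N)=0$ for $N\ge w$. Hence $\binom Nv\binom Nw$ kills $\alpha_v-\alpha_w$ for all large $N$.

For $N=p^r-1$, this integer is prime to $p$. Since $p$ is arbitrary, $\alpha_v=\alpha_w$. So the coherent sequences are exactly the sequences $(\alpha\gamma_w)_w$ with $\alpha\in H^n(X;S)$.

The cup product satisfies the displayed equation. It is the only coherent solution, because $\binom{v+w}{v}$ is prime to $p$ when $v=p^r$ and $w=p^{r+1}$. ∎

Theorem D also has a field-theoretic reading. In [SPS], a twisted topological field theory is an $\underline{\mathrm{Aut}}(\mathbb A^{0|1})$-equivariant function on the space of superpoints in $X$, with values in a line. Dilations of the superpoint give the degree of a form, and odd translations give $d$.

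A Sullivan algebra $M$ is the coordinate ring of an affine superspace with a polynomial action of the same group. Replace the line by this superspace, and call a weight-preserving equivariant function a *field theory twisted by $M$*. Such a function is a homomorphism $M\to\Omega^{\mathrm{gr}}_\Lambda(X)$. Concretely, it is a family of forms of prescribed degrees and weights satisfying polynomial equations
$$d\omega_\alpha=P_\alpha(\omega_\beta:\beta<\alpha).$$

Theorem D then says that every cohomology theory with finitely generated coefficient groups, including its torsion, is given by concordance classes of $0|1$-dimensional field theories with these nonlinear twists.
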